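# Analyticity and finite-cluster tails for the vacant set of random interlacements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the percolation function of the vacant set of random interlacements on $\mathbb Z^d$, $d\ge3$, is analytic on $[0,u_*)$. The main step is that the capacity of a finite cluster has an exponential tail at every level $u\ne u_*$. In dimension three we identify the rate as $(\sqrt u-\sqrt{u_*})^2$. We also find the exact rate for the volume of a subcritical cluster. This gives a law of large numbers, at scale $(\log N)^{d/(d-2)}$, for the largest component left vacant by random walk on the torus.

## 1. Introduction

Let $d\ge3$ and $\beta=d/(d-2)$. Under $\mathbb P_u$, let $\mathcal V$ be the vacant set of random interlacements at level $u$ [17], so that $\mathbb P_u(K\subset\mathcal V)=e^{-u\operatorname{cap}K}$. Let $\mathcal C$ be the cluster of the origin in $\mathcal V$, and let $\theta(u)=\mathbb P_u(|\mathcal C|=\infty)$. There is $u_*\in(0,\infty)$ such that $\theta>0$ on $[0,u_*)$ and $\theta=0$ on $(u_*,\infty)$ [16, 17]. Our main question is whether $u_*$ is the only singularity of $\theta$.

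### Previous results

*Regularity.* Sznitman [19] proved that $\theta$ is $C^1$ on an interval $[0,\hat u)$. Goswami, Rodriguez and Shulzhenko [8] proved $\hat u=u_*$, building on the sharpness theorem of Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira [4]. To my knowledge, $C^1$ is the best regularity known.

Off-critical analyticity is known for Bernoulli percolation [6, 10]. Panagiotis and Severo [13] proved it for level sets of the Gaussian free field, through an exponential capacity tail. They raise the case of interlacements, and they leave the optimal decay rates open even for the free field.

*Finite clusters.* For $u\ne u_*$, the probability of a finite cluster of radius $r$ decays like $e^{-cr}$ if $d\ge4$ and like $e^{-cr/\log r}$ if $d=3$ [8, 9, 14, 15]. This bounds the capacity tail by $\exp(-cn^{1/(d-2)})$ and the volume tail by $\exp(-cn^{1/d})$, with a logarithmic loss in both when $d=3$.

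*The torus.* Run simple random walk on $(\mathbb Z/N\mathbb Z)^d$ for $\lfloor uN^d\rfloor$ steps from a uniform starting point, as in [2]. Let $\mathcal C_{\max}$ be a largest component of the unvisited set. For $u>u_*$ it is known that $|\mathcal C_{\max}|\le(\log N)^{\lambda}$ with high probability, for some $\lambda$ [4, 20]. The radius bounds give any $\lambda>d$.

### New results

**Theorem 1.** The function $\theta$ extends holomorphically to a complex neighbourhood of $[0,u_*)$. More generally, let $G$ be a function of finite sets such that $|G(S)|\le C_\varepsilon e^{\varepsilon\operatorname{cap}S}$ for every $\varepsilon>0$. Then $u\mapsto\mathbb E_u[G(\mathcal C);|\mathcal C|<\infty]$ is analytic on $[0,\infty)\setminus\{u_*\}$.

This covers the truncated susceptibility and the number of clusters per site. Below, infinite sets have infinite capacity.

**Theorem 2.**

(a) For every compact $\mathcal U\subset[0,\infty)\setminus\{u_*\}$ there are $c,C>0$ such that
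$$\mathbb P_u(n\le\operatorname{cap}\mathcal C<\infty)\le Ce^{-cn}\qquad(u\in\mathcal U,\ n\ge1).$$

(b) For $0<u\neq u_*$, as $n\to\infty$,
$$-\log\mathbb P_u(n\le\operatorname{cap}\mathcal C<\infty)\asymp n,\qquad-\log\mathbb P_u(n\le|\mathcal C|<\infty)\asymp n^{(d-2)/d}.$$

(c) For $d=3$ and $0<u\ne u_*$,
$$\lim_{n\to\infty}\frac1n\log\mathbb P_u(n\le\operatorname{cap}\mathcal C<\infty)=-(\sqrt u-\sqrt{u_*})^2 .$$

Put $s_*=\sqrt{u_*}$, and let $\vartheta(t)=\theta(\max(t,0)^2)$, which is non-increasing on $\mathbb R$. For non-negative, compactly supported Lipschitz functions $\Phi$ on $\mathbb R^d$, write $\mathcal D(\Phi)=\frac1{2d}\int|\nabla\Phi|^2$. Define
$$J(s)=\inf\Big\{\mathcal D(\Phi):\int_{\mathbb R^d}\vartheta(s-\Phi)\ge1\Big\},\qquad s>s_*.$$

**Theorem 3.** For $u>u_*$ we have $0<J(\sqrt u)<\infty$ and
$$\lim_{n\to\infty}n^{-(d-2)/d}\log\mathbb P_u(|\mathcal C|\ge n)=-J(\sqrt u).$$

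**Theorem 4.** For $u>u_*$, in probability as $N\to\infty$,
$$\frac{|\mathcal C_{\max}|}{(\log N)^{d/(d-2)}}\longrightarrow\Big(\frac d{J(\sqrt u)}\Big)^{d/(d-2)}.$$

### Method and credit

The starting point is the idea of Goodman and den Hollander [7] for the holes of a Wiener sausage. They measure a vacant component by its capacity and replace it by a lattice animal of boxes. They then control all animals at once, separating the number of excursions near a point from what those excursions do. Volume bounds follow by isoperimetry. They conjectured the tail in Theorem 2(a) for large $u$, but do not consider the regularity of $\theta$ or finite supercritical clusters.

Their union bound needs the number of boxes to be small compared with the cost of the event, and this fails at a fixed level $u$. We replace it by two facts.

1. The equilibrium measure of a connected set cannot concentrate on a sparse set. This holds for all animals simultaneously (Section 3).
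2. Outside an event of probability $O(e^{-H})$, the configuration is described by one function of energy at most $H$, except on a sparse set and $O(H)$ further sites (Section 4).

Several other ideas are borrowed. The passage from tails to analyticity follows [10, 13]. The hierarchical decomposition in Lemma 3.4 is in the style of Gács [5]. Conditioning on excursion endpoints is as in [1, 7]. The use of the isomorphism theorem for large deviations, and the form of $J$, are inspired by [12, 19].

## 2. Notation and quoted results

Distances, diameters and the balls $B(x,r)$ refer to the sup-norm, and $\partial$ is the inner boundary. Two sites are *joined* if a nearest-neighbour path in $\mathcal V$ connects them. Constants $c,C$ may change from line to line.

Let $P_x$ be the law of simple random walk $X$, and let $g(x,y)\asymp(1+|x-y|)^{2-d}$ be its Green function. For finite $K$, let $e_K(x)=1_{x\in K}P_x(X_n\notin K\ \forall n\ge1)$. The total mass of $e_K$ is $\operatorname{cap}K$. For $f$ vanishing at infinity, put $\mathcal E(f)=\frac1{2d}\sum_{\{x,y\}}(f(x)-f(y))^2$, summed over edges.

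We use standard potential theory [11], including Harnack's inequality, the gradient estimate for harmonic functions, and the bound $e_{B(0,r)}\ge c/r$ on $\partial B(0,r)$. We also use
$$\sum_yg(x,y)e_K(y)\le1,\qquad\operatorname{cap}K\ge\frac{|K|}{\max_{x\in K}\sum_{y\in K}g(x,y)}\ge c|K|^{1/\beta}.\tag{2.1}$$
Since $e_K\le e_{K\cap W}$ on $K\cap W$, Dirichlet's principle gives, for $W=\{|f|\ge t\}$,
$$e_K(W)\le\operatorname{cap}W\le\mathcal E(f)/t^2,\qquad|W|\le C(\mathcal E(f)/t^2)^\beta.\tag{2.2}$$

Inside a finite set $K$, the interlacement is given by a Poisson$(u\operatorname{cap}K)$ number of independent walks started from $e_K/\operatorname{cap}K$. Give each visit an independent mean-one exponential holding time, and let $\ell_x$ be the total time spent at $x$. Then $\mathbb E_u\ell_x=u$ and $\mathcal V=\{\ell=0\}$.

We quote six results. The last two are used only for Theorems 2(c) and 4, respectively.

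**(Q1)** [4, Theorem 1.2(i)] For $u>u_*$, $\mathbb P_u(0\text{ is joined to }\partial B(0,r))\le C_ue^{-r^c}$.

**(Q2)** [4, Theorem 1.2(ii)], [8, Theorem 1.1] Let $u<u_*$. For all $v\in[0,u]$, with $\mathbb P_v$-probability at least $1-C_ue^{-r^c}$, both of the following hold:

- $\mathcal V\cap B(0,r)$ has a cluster of diameter at least $r/5$;
- any two of its clusters of diameter at least $r/10$ are joined inside $B(0,2r)$.

Suppose these events hold at all the scales $2^jr$, $j\geq0$. Then $B(0,r)$ meets an infinite cluster, and this cluster contains $0$ if $0$ is joined to $\partial B(0,r)$. We regard this consequence as part of (Q2).

**(Q3)** [18] Let $\varphi,\psi$ be centred Gaussian fields with covariance $g$. They can be coupled with $\ell$ so that $\varphi$ is independent of $\ell$ and
$$\ell+\tfrac12\varphi^2=\tfrac12(\psi+\sqrt{2u})^2.$$

**(Q4)** [3] If a set has measure at least $1/2$ under a finite-dimensional Gaussian law, then its neighbourhood of radius $\sqrt{2H}$ in the Cameron–Martin norm has measure at least $1-\frac12e^{-H}$.

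**(Q5)** [9, Theorem 1.1] For $d=3$ and $u>0$,
$$\liminf_{N\to\infty}\frac{\log N}N\log\mathbb P_u\big((N,0,0)\in\mathcal C,\ |\mathcal C|<\infty\big)\ge-\frac\pi3(\sqrt u-\sqrt{u_*})^2.$$

**(Q6)** [20, Theorem 1.1] Let $u,\alpha>0$ and $\varepsilon\in(0,1)$. There is a coupling under which, with probability $1-O(N^{-\alpha})$, the unvisited set of the torus walk in $B(0,N^{1-\varepsilon})$ lies between the vacant sets at levels $u(1+\varepsilon)$ and $u(1-\varepsilon)$ in that ball.

## 3. Sets that no connected set can charge

For $T\subset\mathbb Z^d$ define
$$\tau(T)=\sup_K\max\Big\{\frac{e_K(T)}{\operatorname{cap}K},\frac{|K\cap T|}{|K|}\Big\},$$
where $K$ ranges over finite connected sets containing $0$. The function $\tau$ is monotone and countably subadditive.

**Lemma 3.1.** For finite $K$, $x\in K$ and $R\ge1$,
$$e_K(x)\operatorname{cap}(K\cap B(x,R))\le Ce_K(B(x,2R)).$$

*Proof.* Let $h(y)$ be the probability that the walk from $y$ never visits $K\setminus B(x,2R)$. Then $h(x)\ge e_K(x)$, and $h$ is harmonic on $B(x,2R)$. By Harnack's inequality, $h\ge c\,e_K(x)$ on $B(x,R)$.

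For $y\in K\cap B(x,R)$, decomposing according to the last visit to $K$ gives
$$c\,e_K(x)\le h(y)\le\sum_{w\in B(x,2R)}g(y,w)e_K(w).$$
Sum this against $e_{K\cap B(x,R)}(y)$ and use (2.1). ∎

**Corollary 3.2.** If $d=3$, then $\max_xe_K(x)\to0$ as $\operatorname{diam}K\to\infty$, uniformly over finite connected $K$.

*Proof.* Let $x\in K$ and $2\le2^j\le\frac12\operatorname{diam}K$. Then $K$ contains a point at each distance $1,\dots,2^j$ from $x$. Applying (2.1) to these points gives $\operatorname{cap}(K\cap B(x,2^j))\ge c2^j/j$. Summing over such $j$,
$$1\ge\sum_yg(x,y)e_K(y)\ge c\sum_j2^{-j}e_K(B(x,2^{j+1}))\ge c\,e_K(x)\sum_j\frac1j .$$
The last sum diverges with $\operatorname{diam}K$. ∎

**Lemma 3.3.** Let $R\ge2$. Suppose that $T\cap B(0,R)=\varnothing$ and that every ball of radius $R$ contains at most $m$ points of $T$. Then $\tau(T)\le CmR^{-1/3}$.

*Proof.* Let $K\ni0$ be finite and connected, and let $\mu$ be either $e_K$ or counting measure on $K$. For $x\in K\cap T$ we have $|K\cap B(x,R/2)|\ge R/2$. Hence $\mu(x)\le CR^{-1/3}\mu(B(x,R))$. This is immediate for counting measure, and follows from Lemma 3.1 and (2.1) for $e_K$. Now sum over $x\in K\cap T$. ∎

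**Lemma 3.4.** There are $b,\rho_0$, depending only on $d$, with the following property. Let $\rho\ge\rho_0$. Let $Z$ be a random set such that $\mathbb P(S\subset Z)\le\rho^{-b|S|}$ for every finite $S$ whose points are at mutual distances greater than $\rho$. Then $\mathbb P(\tau(Z)>1/\rho)\le1/\rho$.

*Proof.* Put $a=3d+6$, $m=2a$, $b=2ad+2$ and $R_j=\rho^{a^j}$. Define $Z_0=Z$ and
$$Z_{j+1}=\{x\in Z_j:|Z_j\cap B(x,2R_{j+1})|\ge m(15R_j)^d\}.$$

We define families of witnesses, starting from $\mathcal W_0(x)=\{\{x\}\}$. The family $\mathcal W_{j+1}(x)$ consists of the unions $S_1\cup\dots\cup S_m$, where $S_i\in\mathcal W_j(x_i)$ and the points $x_i\in B(x,2R_{j+1})$ are at mutual distances greater than $7R_j$. By induction, each member of $\mathcal W_j(x)$ lies in $B(x,3R_j)$ and has mutual distances greater than $\rho$. Choosing the $x_i$ greedily shows that if $x\in Z_j$, then $Z$ contains a member of $\mathcal W_j(x)$. Therefore
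$$\mathbb P(x\in Z_j)\le p_j:=\sum_{S\in\mathcal W_j(0)}\rho^{-b|S|},\qquad p_{j+1}\le\big((5R_{j+1})^dp_j\big)^m.$$

Take $\rho\ge5^d$. If $p_j\le R_j^{-b}$, then $(5R_{j+1})^dp_j\le R_j^{-b/2}$, and so $p_{j+1}\le R_{j+1}^{-b}$. Since $p_0=R_0^{-b}$, these bounds hold for all $j$.

Thus, outside an event of probability at most $\sum_jR_j^{-b/2}\le1/\rho$, each $Z_j$ misses $B(0,2R_{j+1})$. In that case $Z=\bigcup_j(Z_j\setminus Z_{j+1})$. Every ball of radius $R_{j+1}$ contains at most $m(15R_j)^d$ points of $Z_j\setminus Z_{j+1}$. Lemma 3.3 gives
$$\tau(Z)\le C\sum_jR_j^{d-a/3}=C\sum_jR_j^{-2}\le1/\rho$$
for large $\rho$. ∎

## 4. The configuration outside an event of cost $H$

Let $L$ be a large integer. A quantity is *negligible* if it decays faster than every power of $L$. For $z\in L\mathbb Z^d$, define the *box* $Q_z=(z+[0,L)^d)\cap\mathbb Z^d$ and the ball $D_z=B(z,8L)$. Write $\langle\cdot\rangle_z$ for the average over $D_z$. Set
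$$\sigma_z=\langle\ell\rangle_z^{1/2},\qquad Y_z=L^{-d}\,|\{x\in Q_z:x\text{ is joined to }\partial D_z\}|.$$
For $x\in Q_z$, write $\sigma(x)=\sigma_z$ and $Y(x)=Y_z$.

A *crossing site at $z$* is a site of $B(z,2L)$ that is joined to $\partial B(z,4L)$. We call $Q_z$ *glued* if:

- $Q_z$ and each of its $2d$ neighbouring boxes contain a site joined to $\partial D_z$; and
- all crossing sites at $z$ are joined to each other inside $D_z$.

Given $\delta\in(0,1)$, we call $Q_z$ *exceptional* if $\sigma_z\le1/\delta$ and at least one of the following holds:

- **(E1)** $Y_z\notin[\vartheta(\sigma_z+\delta)-\delta,\ \vartheta(\sigma_z-\delta)+\delta]$;
- **(E2)** $\sigma_z\ge s_*+\delta$ and there is a crossing site at $z$;
- **(E3)** $\sigma_z\le s_*-\delta$ and $Q_z$ is not glued.

This event depends only on $\ell$ in $D_z$, and its definition does not involve $u$.

**Proposition 4.1.** Fix $\delta\in(0,1)$ and $k\ge1$. Let $L\ge L_0(\delta,k)$ and $M=L^{4d^2}$. Let $u\ge0$ and $H\ge1$, and let $\Lambda$ be a finite union of boxes. Call a set *small* if it has the form $T\cup F$ with $\tau(T)\le L^{-k}$ and $|F|\le MH$. Under $\mathbb P_u$ the following hold.

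(a) With probability at least $1-Me^{-H}$, the union of the exceptional boxes in $\Lambda$ is small.

(b) With probability at least $1-e^{-H}$, there is $f$ vanishing at infinity, with $\mathcal E(f)\le H$, such that the set
$$\big\{x\in\Lambda:\big|\sigma(x)-|\sqrt u+f(x)|\big|>\delta\big\}$$
is small.

(c) Let $f$ be deterministic and finitely supported, with $\mathcal E(f)\le H-1$. With probability at least $\frac14e^{-\mathcal E(f)}$, the set $\{x\in\Lambda:\sigma(x)>|\sqrt u+f(x)|+\delta\}$ is small.

### Proof of part (a)

**Lemma 4.2.** For fixed $\delta$, the quantity $\sup_{v\ge0}\mathbb P_v(Q_z\text{ is exceptional})$ is negligible.

*Proof.* We first show that, for fixed $v\ne u_*$ and $\eta>0$,
$$\mathbb P_v(|\sigma_z-\sqrt v|>\eta)+\mathbb P_v(|Y_z-\theta(v)|>\eta)\quad\text{is negligible}.\tag{4.1}$$
Let $r=\lfloor L^{1/(4d)}\rfloor$, and let $Y'$ be the fraction of sites $x\in Q_z$ joined to $\partial B(x,r)$. By (Q1) or (Q2), $Y'=Y_z$ outside an event of negligible probability. Also $\mathbb E_vY'\to\theta(v)$.

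Write the interlacement as a superposition of $L^{d-2}$ independent interlacements of level $vL^{2-d}$. Each has a Poisson number, of bounded mean, of trajectories meeting $D_z$. So its number of visits to $D_z$, and the time it spends there, are $O(L^2)$ in every moment norm $\|\cdot\|_q$. Resampling one of these interlacements therefore changes $\langle\ell\rangle_z$ and $Y'$ by $O(r^dL^{2-d})$ in that norm.

By Burkholder's inequality for the Doob martingales, both variables differ from their means by $O(r^dL^{-(d-2)/2})=O(L^{-1/4})$ in $\|\cdot\|_q$, for every $q\geq2$. This proves (4.1).

Now fix $0=t_0<\dots<t_m$, avoiding $s_*$, with gaps at most $\delta/4$ and with $t_m>1+1/\delta$. Couple all levels monotonically, so that $\sigma_z$ increases and $Y_z$ decreases with the level. Outside an event of negligible probability, at each level $t_i^2$ we have $|\sigma_z-t_i|\le\delta/4$ and $|Y_z-\vartheta(t_i)|\le\delta$. Assume these inequalities and consider any level $v$.

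If $\sqrt v\ge t_m$, then $\sigma_z>1/\delta$, so the box is not exceptional. If $t_i\le\sqrt v\le t_{i+1}$, then all three numbers are within $\delta/2$ of $\sigma_z$. This has three consequences.

- (E1) fails, by monotonicity.
- (E2) requires $\sqrt v\ge s_*+\delta/2$. At such levels a crossing site has uniformly negligible probability, by (Q1) and monotonicity.
- (E3) requires $\sqrt v\le s_*-\delta/2$. At such levels failure to be glued has uniformly negligible probability. Indeed, by (Q2), each of the $2d+1$ boxes meets an infinite cluster and uniqueness holds at scale $4L$. ∎

**Lemma 4.3.** Let $U_z=B(z,L^{d+3})$. There is a negligible $p_L>0$ such that, for all $u\ge0$,
$$\mathbb P_u\big(Q_z\text{ is exceptional}\mid\ell_y,\ y\notin U_z\big)\le p_L\quad\text{a.s.}$$

*Proof.* Write $D=D_z$ and $U=U_z$. Consider a walk started from $e_D/\operatorname{cap}D$ and stopped at its last visit to $D$. Its law $\nu$ gives a path $\gamma$ from $y$ to $y'$, with $|\gamma|$ steps, the mass
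$$\nu(\gamma)=e_D(y)(2d)^{-|\gamma|}e_D(y')/\operatorname{cap}D.$$
We have $\nu(\gamma\not\subset U)=O(L^{-d-2})$.

Condition on all parts of all trajectories outside $U$, with their holding times, and on which of the sojourns in $U$ visit $D$. Let $n$ be the number of sojourns that do. By the Markov property the sojourns are conditionally independent, with laws proportional to $(2d)^{-\text{length}}$ on the admissible paths.

Consider a sojourn that visits $D$, preceded by the site $w\notin U$ and followed by the site $w'\notin U$. Let $\gamma$ be its part between the first and last visits to $D$. By time reversal, the law of $\gamma$ is proportional to
$$q(y,w)(2d)^{-|\gamma|}q(y',w')1_{\gamma\subset U},\qquad q(y,w)=P_y(t_U<t_D^+,\ X_{t_U}=w).$$
Here $y,y'\in\partial D$ are the endpoints of $\gamma$, $t_U$ is the exit time from $U$, and $t_D^+$ is the return time to $D$.

The function $h(y)=P_y(X_{t_U}=w)$ is positive and harmonic in $U$. So $h=h(z)(1+O(L^{-d-2}))$ on $D$. For $y\in\partial D$ it follows that
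$$\begin{aligned}q(y,w)&=h(y)-E_y[h(X_{t_D^+});\,t_D^+<t_U]\\&=h(z)\big(e_D(y)+O(L^{-d-2})\big)=h(z)e_D(y)\big(1+O(L^{-d-1})\big).\end{aligned}$$
The conditional law of $\gamma$ is therefore at most $(1+CL^{-d-1})\nu$.

Suppose $n\le L^{d+1}$. Then the joint law of the $n$ paths is at most $C\nu^{\otimes n}$. At level $v=n/\operatorname{cap}D$, exactly $n$ trajectories meet $D$ with probability at least $c/\sqrt{n+1}$, and their paths then have law $\nu^{\otimes n}$. So the conditional probability is at most $C\sqrt{n+1}\,\mathbb P_v(Q_z\text{ is exceptional})$. This is negligible by Lemma 4.2.

Suppose $n>L^{d+1}$. The time spent in $D$ dominates a sum of $n$ independent exponential variables. So $\sigma_z\le1/\delta$ has conditional probability at most $2^{-n}e^{|D|/\delta^2}$, which is also negligible. ∎

We now prove (a). Split $L\mathbb Z^d$ into $(2L^{d+2})^d$ classes modulo $2L^{d+3}\mathbb Z^d$. For distinct $z,z'$ in one class, $D_{z'}$ is disjoint from $U_z$. By Lemma 4.3, the exceptional boxes of one class in $\Lambda$ are stochastically dominated by $\{z:\xi_z>t+1\}$. Here the $\xi_z$ are independent standard normal variables, and $t$ is defined by $\mathbb P(\xi_z>t+1)=p_L$.

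For large $L$ we have $\mathbb P(\xi_z>t)\le\sqrt{p_L}$, which is still negligible. By Lemma 3.4 with $\rho=ML^k$, the set of vectors $\xi$ satisfying
$$\tau\Big(\bigcup_{z:\,\xi_z>t}Q_z\Big)\le L^{-k}/M$$
has probability at least $1/2$. By (Q4), with probability at least $1-e^{-H}$, we can write $\xi=\xi'+\xi''$ with $\xi'$ in this set and $\sum_z(\xi_z'')^2\le2H$. Then
$$\{\xi>t+1\}\subset\{\xi'>t\}\cup\{\xi''>1\},\qquad|\{\xi''>1\}|\le2H.$$
Take the union over the classes. Since $2L^d(2L^{d+2})^d\le M$, this proves (a). ∎

### Proof of parts (b) and (c)

Fix $\eta\in(0,1)$. Call $Q_z$ *typical* for a field $\zeta$ if $|\langle\zeta\rangle_z|\le\eta$ and $|\langle\zeta^2\rangle_z-g(0,0)|\le\eta$.

**Lemma 4.4.** For $L\geq L_0(\eta,k)$, with probability at least $1/2$, the union of the boxes that are not typical for $\varphi$ has $\tau\le\frac12L^{-k}$.

*Proof.* Let $\Pi$ be the transition matrix of the lazy walk. It is positive semidefinite, and $g=\frac12\sum_{n\ge0}\Pi^n$. Put $r_{-1}=0$ and $r_j=2^j\lceil\sqrt L\rceil$ for $j\geq0$. We use the standard decomposition $\varphi=\sum_{j\ge0}\varphi^j$ into independent Gaussian fields with covariances $\frac12\sum_{r_{j-1}\le n<r_j}\Pi^n$. The field $\varphi^j$ is independent on sets at distance at least $r_j$. For $j\ge1$ its variance is at most $Cr_j^{-1/2}$.

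For $j\ge1$, let $Z_j$ be the union of the boxes with $\max_{D_z}|\varphi^j|>r_j^{-1/8}$. A given box lies in $Z_j$ with probability at most $CL^d\exp(-cr_j^{1/4})$.

Let $Z_0$ be the union of the boxes where $\langle\varphi^0\rangle_z$ or $\langle(\varphi^0)^2\rangle_z$ differs from its mean by more than $\eta/2$. Each residue class of $D_z$ modulo $r_0$ carries at least $cL^{d/2}$ independent variables. So both deviations are $O(L^{-d/4})$ in every moment norm, and a given box lies in $Z_0$ with negligible probability.

For large $L$, Lemma 3.4 applies to every $Z_j$ with $\rho=r_j^{2k+4}\ge2^jL^{k+2}$. Hence $\tau(\bigcup_jZ_j)\le2L^{-k-2}$ with probability at least $1-2L^{-k-2}$.

For a box outside this union, $|\varphi-\varphi^0|\le CL^{-1/16}$ on $D_z$. The variance of $\varphi^0$ tends to $g(0,0)$, so such a box is typical when $L$ is large. ∎

Restrict all fields to the finite set $\bigcup_{Q_z\subset\Lambda}D_z$. Let $\mathcal A$ be the set of fields whose atypical boxes in $\Lambda$ have a union with $\tau\le\frac12L^{-k}$. Then $\mathcal A=-\mathcal A$ and $\mathbb P(\varphi\in\mathcal A)\ge1/2$.

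The squared Cameron–Martin norm of a vector is the least energy $\mathcal E$ of an extension vanishing at infinity. So (Q4) gives
$$\mathbb P(\varphi\notin\mathcal A_H)\le\tfrac12e^{-H},\qquad\mathcal A_H=\{\zeta+\sqrt2f:\zeta\in\mathcal A,\ \mathcal E(f)\le H\}.\tag{4.2}$$

We need two deterministic observations. First, call $Q_z$ *rough* for $f$ if the oscillation of $f$ on $D_z$ exceeds $\eta$. Then $f$ has an increment of at least $\eta/(16dL)$ along some edge of $D_z$. Each edge lies in a bounded number of the sets $D_z$. So if $\mathcal E(f)\le H$ and $L$ is large, the rough boxes contain at most $CL^{d+2}H/\eta^2\le MH/2$ sites.

Second, suppose that $Q_z$ is typical for $\zeta$ and not rough for a function $h$. Expanding the square gives, for $x\in Q_z$,
$$\Big|\tfrac12\big\langle(\zeta+\sqrt2h)^2\big\rangle_z-\tfrac12g(0,0)-h(x)^2\Big|\le C\eta(1+|h(x)|).\tag{4.3}$$

*Part (b).* Use the coupling (Q3). Suppose that $\varphi\in\mathcal A$ and $\psi=\zeta+\sqrt2f\in\mathcal A_H$. Discard the boxes that are atypical for $\varphi$ or $\zeta$, or rough for $f$. Their union is small.

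On the other boxes, apply (4.3) to $\zeta$ with $h=\sqrt u+f$, and to $\varphi$ with the zero function. Subtracting gives
$$|\sigma(x)^2-h(x)^2|\le C\eta(1+|h(x)|).$$
Considering $|h(x)|\le1$ and $|h(x)|>1$ separately, we obtain $|\sigma(x)-|h(x)||\le C\sqrt\eta$. Choose $\eta$ so that this is at most $\delta$.

Thus the event $E$ in (b) contains $\{\varphi\in\mathcal A,\ \psi\in\mathcal A_H\}$. But $E$ depends only on $\ell$, which is independent of $\varphi$. Therefore
$$\tfrac12\mathbb P(E^c)\le\mathbb P(E^c,\ \varphi\in\mathcal A)\le\mathbb P(\psi\notin\mathcal A_H)\le\tfrac12e^{-H}.$$

*Part (c).* The Cameron–Martin formula and the symmetry of $\mathcal A$ give $\mathbb P(\psi\in\mathcal A+\sqrt2f)\ge\frac12e^{-\mathcal E(f)}$. Combine this with (4.2) and $H\geq\mathcal E(f)+1$. With probability at least $\frac14e^{-\mathcal E(f)}$,
$$\psi=\zeta+\sqrt2f,\qquad\varphi=\zeta'+\sqrt2f',\qquad\zeta,\zeta'\in\mathcal A,\quad\mathcal E(f')\le H.$$
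Discard the boxes that are atypical for $\zeta$ or $\zeta'$, or rough for $f$ or $f'$. Their union is small.

On the other boxes, (4.3) gives $\langle\varphi^2\rangle_z\ge g(0,0)-C\eta$. With $h=\sqrt u+f$, it follows that $\sigma(x)^2\le h(x)^2+C\eta(1+|h(x)|)$. Hence $\sigma(x)\le|h(x)|+\delta$ if $\eta$ is small enough. ∎

## 5. Capacity tails and analyticity

### The lattice animal

Apply Proposition 4.1(a) and (b) with $k=1$ and $L\geq4$. With probability at least $1-2Me^{-H}$ there are a function $f$ and a set $Z=T\cup F$ such that
$$\mathcal E(f)\le H,\qquad\tau(T)\le2/L,\qquad|F|\le2MH,\tag{5.1}$$
and such that every $x\in\Lambda\setminus Z$ lies in a non-exceptional box and satisfies
$$|\sigma(x)-\sqrt u|\le|f(x)|+\delta.\tag{5.2}$$

Work on this event, and suppose that $\mathcal C\subset\Lambda$ and $\operatorname{diam}\mathcal C>16L$. Let $K$ be the union of the boxes meeting $\mathcal C$. It is finite and connected, and it contains $0$.

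Every site of $\mathcal C\cap Q_z$ is joined to $\partial D_z$, and so is a crossing site at $z$. By (E2),
$$x\in K\setminus Z\quad\Longrightarrow\quad\sigma(x)<s_*+\delta\ \text{ or }\ \sigma(x)>1/\delta.\tag{5.3}$$
If $Q_z\subset K$ is glued, then $\mathcal C$ meets all $2d$ neighbouring boxes, so $e_K$ vanishes on $Q_z$. By (E3),
$$x\in K\setminus Z,\ e_K(x)>0\quad\Longrightarrow\quad|\sigma(x)-s_*|<\delta\ \text{ or }\ \sigma(x)>1/\delta.\tag{5.4}$$

### Upper bounds in Theorem 2

Let $a=\min_{u\in\mathcal U}|\sqrt u-s_*|$. Choose $\delta<a/4$ with $1/\delta\ge a+\max_{\mathcal U}\sqrt u$. By (5.2) and (5.4), the measure $e_K$ is carried by $T\cup F\cup\{|f|\ge a-2\delta\}$. So (5.1) and (2.2) give
$$\Big(1-\frac2L\Big)\operatorname{cap}K\le H\Big(2M\max_xe_K(x)+\frac1{(a-2\delta)^2}\Big).\tag{5.5}$$

Take $H=\kappa n$. For large $n$, the condition $\operatorname{cap}\mathcal C\ge n$ forces $\operatorname{diam}\mathcal C>16L$. Since $e_K\le1$, it contradicts (5.5) if $\kappa$ is a small enough constant. Thus
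$$\mathbb P_u(\operatorname{cap}\mathcal C\ge n,\ \mathcal C\subset\Lambda)\le2Me^{-\kappa n}.$$
No constant depends on $\Lambda$ or on $u\in\mathcal U$. Letting $\Lambda\uparrow\mathbb Z^d$ proves (a). With (2.1), it also gives the upper bounds on both probabilities in (b).

Now let $d=3$ and $\mathcal U=\{u\}$. By Corollary 3.2, $\max e_K\to0$ as $n\to\infty$. So the same argument works for every $\kappa<(1-2/L)(a-2\delta)^2$. Taking $\delta$ small and then $L$ large gives the upper bound in (c).

### Proof of Theorem 1

Let $S$ be a possible finite value of $\mathcal C$. Let $\bar S$ consist of $S$ and its neighbours, with $\bar S=\{0\}$ if $S$ is empty. By subadditivity,
$$c_S:=\operatorname{cap}\bar S\le(2d+1)\operatorname{cap}S+1.$$
The event $\{\mathcal C=S\}$ depends only on the configuration in $\bar S$. Conditioning on the number of trajectories meeting $\bar S$ gives
$$p_S(u):=\mathbb P_u(\mathcal C=S)=e^{-uc_S}\sum_{j\ge0}\frac{(uc_S)^j}{j!}\,\pi_j(S),\tag{5.6}$$
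where $\pi_j(S)\in[0,1]$ does not depend on $u$. So $p_S$ is entire, and
$$|p_S(w)|\le e^{(v-\operatorname{Re}w)c_S}p_S(v)\qquad\text{for complex }w\text{ with }|w|\le v.$$

Fix $u\ge0$ with $u\ne u_*$. For $r>0$, take $v=u+r$. Then
$$\sum_S|G(S)|\sup_{|w-u|\le r}|p_S(w)|\le\mathbb E_{u+r}\big[|G(\mathcal C)|e^{2rc_{\mathcal C}};\ |\mathcal C|<\infty\big].$$
The rate in Theorem 2(a) is uniform near $u$, so the right side is finite for small $r$. Hence $\sum_SG(S)p_S(w)$ converges uniformly on the disc and is holomorphic in its interior. Taking $G=1$ gives $1-\theta$. ∎

### Lower bounds in Theorem 2

Fix $u>0$, and put $v=u_*+1$ and $w=v^2/u$. We have $\mathbb P_v(B(0,N)\subset\mathcal V)\ge e^{-CN^{d-2}}$. Let $\mathcal S$ be the family of finite connected sets $S\supset B(0,N)$ with $c_S\le C_1N^{d-2}$. By (a), if $C_1$ is large, then $\mathbb P_v(\mathcal C\in\mathcal S)\ge\frac12e^{-CN^{d-2}}$.

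Cauchy–Schwarz in (5.6) gives $p_S(v)\le e^{(u+w)c_S/2}\sqrt{p_S(u)p_S(w)}$. Summing over $\mathcal S$ and using Cauchy–Schwarz again,
$$\mathbb P_u(\mathcal C\in\mathcal S)\ge e^{-(u+w)C_1N^{d-2}}\,\mathbb P_v(\mathcal C\in\mathcal S)^2\ge e^{-C_uN^{d-2}}.$$
Members of $\mathcal S$ have volume at least $N^d$ and capacity at least $cN^{d-2}$. This completes (b).

For (c), suppose $(N,0,0)\in\mathcal C$. Choose a point of $\mathcal C$ with first coordinate $i$ for each $0\le i\le N$. Since $g(0,x)\sim3/(2\pi\|x\|_2)$, applying (2.1) to these points gives
$$\operatorname{cap}\mathcal C\ge(\pi/3-o(1))\,N/\log N.$$
The lower bound now follows from (Q5). ∎

## 6. The volume of a subcritical cluster

The number $J(s)$ is finite because $\vartheta(0)=1$. It is positive by Sobolev's inequality, since an admissible $\Phi$ is at least $s-s_*$ on a set of volume at least one. By scaling, every $\Phi$ satisfies
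$$\int\vartheta(s-\Phi)\le\big(\mathcal D(\Phi)/J(s)\big)^\beta.\tag{6.1}$$

Moreover, $J$ is continuous. Indeed, let $s'>s>s_*$ and $\lambda=(s'-s_*)/(s-s_*)$. Wherever $s-\Phi\le s_*$, we have $s'-\lambda\Phi\le s-\Phi$. Hence $J(s)\le J(s')\le\lambda^2J(s)$.

From now on, $s=\sqrt u>s_*$.

### Upper bound in Theorem 3

Use the animal $K$ of Section 5, with $\delta$ small in terms of $u$. By (5.2), (5.3) and (E1), each $x\in K\setminus Z$ satisfies one of the following:

- $|f(x)|\ge1/(2\delta)$;
- $|f(x)|\ge(s-s_*)/2$ and $Y(x)\le\vartheta(s-2\delta-|f(x)|)+\delta$.

By (2.2) and (5.1), $|K|\le\frac2L|K|+2MH+C_uH^\beta$. So $|K|\le4MH+C_uH^\beta$, where $C_u$ does not depend on $\delta$ or $L$. Also,
$$|\mathcal C|\le\sum_{x\in K}Y(x)\le\Big(\frac2L+\delta\Big)|K|+2MH+C(\delta^2H)^\beta+\sum_{x}\vartheta(s-2\delta-|f(x)|).$$

Let $\Phi$ be the multilinear interpolation of the finitely supported function $(|f|-\delta)_+$. On a unit cube, each partial derivative of $\Phi$ is a convex combination of the increments along the parallel edges. Jensen's inequality therefore gives $\mathcal D(\Phi)\le\mathcal E(f)\le H$.

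For all but $CH/\delta^2$ sites $x$, the function $f$ oscillates by at most $\delta$ on the corners of $x+[0,1]^d$. For those sites, $\Phi\ge|f(x)|-2\delta$ on that cube. So the last sum is at most $CH/\delta^2+\int\vartheta(s-4\delta-\Phi)$. By (6.1),
$$|\mathcal C|\le H^\beta\Big(J(s-4\delta)^{-\beta}+C_u(\delta+1/L)\Big)+C_{\delta,L}H.$$

Given $0<\kappa<J(s)$, take $H=\kappa n^{1/\beta}$. Choose $\delta$ small and then $L$ large. For large $n$, the right side is less than $n$, while $|\mathcal C|\geq n$ forces $\operatorname{diam}\mathcal C>16L$. Letting $\Lambda\uparrow\mathbb Z^d$ gives $\mathbb P_u(|\mathcal C|\ge n)\le2Me^{-\kappa n^{1/\beta}}$.

### Lower bound in Theorem 3

*Choice of profile.* Fix $0<\gamma<\min(s_*,1/2)$. Choose $\Phi$ with
$$\int\vartheta(s+\gamma-\Phi)\ge1,\qquad\mathcal D(\Phi)\le J(s+\gamma)+\gamma.$$
By Pólya–Szegő rearrangement we may take $\Phi$ radial and non-increasing. The integrand vanishes outside the Euclidean ball $O=\{\Phi\ge s+\gamma-s_*\}$. On $O$ we have $(s-\Phi)_+\le s_*-\gamma$.

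Since $\theta$ is continuous on $[0,u_*)$, we can fix $\delta<\min(\gamma/4,1/s_*)$ such that
$$\vartheta(t+3\delta)-\delta\ge\vartheta(t)-\gamma/|O|\qquad(0\le t\le s_*-\gamma).\tag{6.2}$$
For large $N$, define
$$f(x)=-\int_{[0,1]^d}(\Phi\wedge s)\Big(\frac{x+y}N\Big)\,dy.$$
Jensen's inequality gives $\mathcal E(f)\le\mathcal D(\Phi)N^{d-2}$.

*Almost all boxes are glued.* Take
$$k=20d^3,\qquad L=\lfloor N^{1/(10d^2)}\rfloor,\qquad H=(\mathcal D(\Phi)+1)N^{d-2}.$$
Then $ML^d\le N^{1/2}$. Let $\Lambda$ be the union of the boxes $Q_z$ whose cubes $z+[0,L]^d$ meet $NO$. It lies in a ball $B(0,CN)$, and $L^{-k}|B(0,CN)|<1$. So a set $T$ with $\tau(T)\le L^{-k}$ misses $\Lambda$, and small subsets of $\Lambda$ have at most $MH$ sites.

The events in Proposition 4.1(a) and (c) hold together with probability at least $\frac18e^{-\mathcal D(\Phi)N^{d-2}}$. On their intersection, discard the boxes that meet either small set. There are at most $2MH$ of them.

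Let $Q_z$ be a retained box, and let $y\in NO$ lie in its cube. Since $\Phi$ is Lipschitz and $L/N\to0$,
$$\sigma_z\le(s-\Phi(y/N))_++2\delta\le s_*-\delta.$$
The box is not exceptional, so it is glued. By (E1) and (6.2),
$$Y_z\ge\vartheta(s+\gamma-\Phi(y/N))-\gamma/|O|.\tag{6.3}$$

*One large cluster.* Group the retained cubes into components under face adjacency. Let $v_i$ be the volumes that these components cover in $NO$, and let $V=|NO|$. The discarded cubes have total volume $o(N^d)$ and total surface area $O(MHL^{d-1})=o(N^{d-1})$. The relative isoperimetric inequality in a ball gives
$$\sum_i\min(v_i,V-v_i)^{(d-1)/d}=o(N^{d-1}).$$
Hence $\sum_i\min(v_i,V-v_i)=o(N^d)$. Since $\sum_iv_i=V-o(N^d)$, one component covers volume $V-o(N^d)$.

If $Q_z$ and $Q_{z'}$ are adjacent and glued, then $Q_{z'}$ contains a site joined to $\partial D_z$. That site is a crossing site at both $z$ and $z'$. Therefore all sites counted by the $Y_z$ in the large component belong to one vacant cluster. By (6.3), this cluster has at least $(1-\gamma-o(1))N^d$ sites.

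Translation invariance now gives, for large $N$,
$$\mathbb P_u\big(|\mathcal C|\ge(1-2\gamma)N^d\big)\ge\frac1{8|\Lambda|}\,e^{-(J(s+\gamma)+\gamma)N^{d-2}}.$$
Take $N=\lceil(n/(1-2\gamma))^{1/d}\rceil$. Let $n\to\infty$ and then $\gamma\to0$. Continuity of $J$ completes the proof of Theorem 3. ∎

## 7. Proof of Theorem 4

Fix $\eta\in(0,1)$, and let
$$n_\pm=\big\lceil\big((1\pm\eta)\,d\log N/J(\sqrt u)\big)^\beta\big\rceil.$$
The event that the cluster of $x$ has at least $n$ sites is increasing in the vacant set and depends only on $B(x,n)$.

*Upper bound.* By Theorem 3 and continuity of $J$, for small $\varepsilon$ we have $\mathbb P_{u(1-\varepsilon)}(|\mathcal C|\ge n_+)=o(N^{-d})$. Apply (Q6) with $\alpha=d+1$ and sum over the sites of the torus. This gives $|\mathcal C_{\max}|<n_+$ with high probability.

*Lower bound.* Choose $\varepsilon<\eta/4$ so small that, with $v=u(1+\varepsilon)$ and $N$ large,
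$$q:=\mathbb P_v(|\mathcal C|\ge n_-)\ge N^{-d(1-\eta/2)}.$$
Let $\Gamma$ be a grid of spacing $\lceil N^\varepsilon\rceil$ in $B(0,N^{1-\varepsilon}/2)$. Then $|\Gamma|\asymp N^{d(1-2\varepsilon)}$, so $q|\Gamma|\to\infty$. For $x\in\Gamma$, let $E_x$ be the event that the cluster of $x$ at level $v$ has at least $n_-$ sites.

Take distinct $x,y\in\Gamma$. The number of trajectories meeting both $B(x,n_-)$ and $B(y,n_-)$ is Poisson with mean
$$\mu\le C\,v\,n_-^{2(d-2)}N^{-\varepsilon(d-2)}=o(1).$$
Let $E_y'\supset E_y$ be the event that $E_y$ holds after deleting all trajectories that meet $B(x,n_-)$. It is independent of the deleted trajectories. Consequently,
$$\mathbb P_v(E_x\cap E_y)\le q\,\mathbb P_v(E_y'),\qquad q\ge e^{-\mu}\,\mathbb P_v(E_y').$$
So $\mathbb P_v(E_x\cap E_y)\le(1+o(1))q^2$, uniformly in $x\ne y$.

By Chebyshev's inequality, some $E_x$ occurs with high probability. By (Q6), $|\mathcal C_{\max}|\ge n_-$ with high probability. Since $\eta$ was arbitrary, the theorem follows. ∎
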